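\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{conj}[thm]{\sc Conjecture}
\newcommand{\blob}{\quad\rule{5pt}{5pt}\medskip}
\newcommand{\rem}{\noindent\emph{Remark:} }
\newcommand{\pf}{\noindent{\sc Proof}: }
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\be}{\beta}
\newcommand{\pa}{\partial}

\begin{document}
\title{\bf On Bean's conjecture for the area\\ enclosed by a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bean's conjecture on the largest area of the region $|F(x,y)|\le 1$, for a
binary form $F$ of given degree and discriminant, is proved in every degree,
with all cases of equality. Representing the form by its roots, we show that a
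power of the discriminant is a convex function of the side lengths of an
associated polygon. The convexity extends to polygons with arbitrary angles.
It also yields an inequality of Brunn--Minkowski type for the determinant of
the Laplacian on convex plane domains.
\end{abstract}

\section{Introduction}

Mahler discovered \cite{Mah} that the number of solutions of a Thue inequality
is governed by an area. For a binary form $F(X,Y)$ of degree $n\ge3$ let
\begin{equation}
A_F=\mbox{area}\,\{(x,y)\in\R^2:\ |F(x,y)|\le1\}.
\end{equation}
If $F$ has integer coefficients and is irreducible over $\mathbb{Q}$, then the
number $N_F(h)$ of integer solutions of $|F(x,y)|\le h$ satisfies
\begin{equation}
N_F(h)=A_F\,h^{2/n}+O_F\big(h^{1/(n-1)}\big). \label{mahler}
\end{equation}
The same area enters the asymptotic count of the integers represented by $F$
\cite{SX}, so one would like to know how large it can be. It has to be measured
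against the discriminant $D_F$. The combination
\begin{equation}
Q(F)=|D_F|^{1/n(n-1)}A_F
\end{equation}
does not change when $F$ is multiplied by a constant or composed with an
element of $GL_2(\R)$. Let $M_n$ be the supremum of $Q$ over all forms of degree
$n$ with complex coefficients and $D_F\ne0$, and let $B$ be the beta function.
The basic result is the following \cite{B1}.

\begin{thm}[\rm Bean]
For all $n\ge3$,
\begin{equation}
M_n\le M_3=3B(\tfrac13,\tfrac13)=15.899\ldots
\end{equation}
\end{thm}
Bean's proof applies H\"older's inequality to the $n$ forms obtained by dropping
one linear factor of $F$. This gives $M_n\le M_{n-1}$, but with a loss at every
step. He also determined $M_4$, showed that only forms with real roots have to
be considered, and conjectured that in every degree the maximum belongs to the
form whose zero lines are equally spaced \cite{B1,B2}. Later he observed that
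for real roots $A_F$ is the perimeter of an equiangular polygon \cite{B3}. Bean
and Laugesen \cite{BL} recast the conjecture in terms of such polygons and of
harmonic measure; see also \cite{Mos}. As far as we know, it has remained open
for every $n\ge5$.

We prove the conjecture for all $n$. The result (theorem~\ref{main}) is the
sharp inequality
\begin{equation}
|D_F|^{1/n(n-1)}A_F\ \le\ 2^{1-2/n}\,n^{1/(n-1)}\,
B\big(\tfrac12-\tfrac1n,\tfrac12\big), \label{sharp}
\end{equation}
whose right side tends to $2\pi$ as $n\to\infty$.

Our setting resembles the one in which Schupp \cite{Sch} proved the first
nontrivial cases of Lieb's conjecture on the Wehrl entropy of spin states. (Lieb
and Solovej \cite{LS} later proved that conjecture in full.) A state of spin
$n/2$ is a binary form of degree $n$, and hence a set of $n$ points on a sphere,
the stars of Majorana \cite{Maj}. Schupp's integrands factorize over the stars,
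and their logarithms are sums of Coulomb potentials. In this way he reduced the
entropy for low spin to an expression in the mutual distances of the stars.

The area $A_F$ is an integral of the same kind. It is the partition function of
a charge that is confined to a great circle and attracted by $n$ fixed sources,
while $D_F$ records the repulsion among the sources. Clustering the stars
increases the first factor and decreases the second. Along the orbits of
$GL_2(\R)$ the two effects cancel exactly, which is why rough estimates do not
decide the matter.

We cannot evaluate $A_F$ in closed form, but the factorization allows us to
differentiate it. With the side lengths of Bean's polygon as coordinates, $A_F$
becomes linear. The second derivative of $|D_F|^{-1/n(n-1)}$ in these
coordinates contains no integrals. It depends only on the rates at which the
mutual distances of the stars change, and it turns out to be a sum of squares
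(theorem~\ref{convex}). This convexity is the new ingredient, and the conjecture
follows from it by symmetry.

In the limit of infinite degree the discriminant turns into the determinant of
the Laplacian. The convexity survives as an inequality for Minkowski sums of
convex domains (theorem~\ref{det}), which also appears to be new.

\section{Binary forms and their stars}

Every binary form splits into linear factors over $\C$, and its discriminant is
defined by
\begin{equation}
F=\prod_{k=1}^n(p_kX-q_kY),\qquad D_F=\prod_{i<k}(p_iq_k-p_kq_i)^2 .
\end{equation}
The stars of $F$ are the points $x_k=q_k/p_k$ of the Riemann sphere. They are
distinct exactly when $D_F\neq0$, which we assume throughout. Real linear
substitutions act on the stars by real M\"obius transformations, so they
preserve the great circle $\R\cup\{\infty\}$.

Multiplying $F$ by $\lambda\ne0$ multiplies $A_F$ by $|\lambda|^{-2/n}$ and
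$D_F$ by $\lambda^{2n-2}$. Composing $F$ with $T\in GL_2(\R)$ multiplies them by
$|\det T|^{-1}$ and $(\det T)^{n(n-1)}$. Thus $Q$ is invariant, and we call two
forms \emph{equivalent} if they are related by these operations. After a
rotation of the plane we have $F(1,0)\ne0$, so it is enough to consider
\begin{equation}
F(X,Y)=\prod_{k=1}^n(X-x_kY),\qquad x_k\in\C. \label{normal}
\end{equation}
In the coordinates $t=x/y$ and $y$, the area element is $|y|\,dy\,dt$ and the
region $|F|\le1$ is $|y|\le|F(t,1)|^{-1/n}$. Hence
\begin{equation}
A_F=\int_\R\prod_{k=1}^n|t-x_k|^{-2/n}\,dt,\qquad
Q(F)=A_F\prod_{i<k}|x_i-x_k|^{2/n(n-1)}. \label{stars}
\end{equation}
The integral is finite because the stars are distinct and $n\ge3$.

The candidate for the maximum is
\begin{equation}
F_n^*(X,Y)=\prod_{k=1}^n\Big(X\sin\frac{k\pi}{n}-Y\cos\frac{k\pi}{n}\Big).
\end{equation}
Since $|F_n^*(\cos\phi,\sin\phi)|=2^{1-n}|\sin n\phi|$, polar coordinates give
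\begin{equation}
A_{F_n^*}=\frac12\int_0^{2\pi}\big(2^{1-n}|\sin n\phi|\big)^{-2/n}d\phi
=4^{1-1/n}B\big(\tfrac12-\tfrac1n,\tfrac12\big).
\end{equation}
Its discriminant has modulus
$\prod_{i\ne k}|\sin((i-k)\pi/n)|=(2^{1-n}n)^n$. Therefore
\begin{equation}
Q_n:=Q(F_n^*)=2^{1-2/n}\,n^{1/(n-1)}B\big(\tfrac12-\tfrac1n,\tfrac12\big),
\label{Qn}
\end{equation}
and $Q_n\to2B(\frac12,\frac12)=2\pi$.

\begin{conj}[\rm Bean] \label{bean}
For every form $F$ of degree $n\ge3$ with complex coefficients and $D_F\ne0$,
\begin{equation}
Q(F)\le Q_n,
\end{equation}
with equality if and only if $F$ is equivalent to $F_n^*$. In particular
$M_n\to2\pi$.
\end{conj}

\rem Any three real stars can be moved to any other three, and four real stars
have a single invariant, their cross ratio. From $n=5$ on the problem has
several variables.

\section{Proof of Bean's conjecture}

We first move the stars onto the real line and pass to polygons. Then we prove
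the convexity theorem and apply it to polygons with equal angles.

\begin{lemma} \label{real}
If a star of the form (\ref{normal}) is not real, then there is a form
$\tilde F$ of the same degree, with distinct real stars, such that
$Q(\tilde F)>Q(F)$.
\end{lemma}

\rem The reduction to real stars is due to Bean \cite{B1}. We include a proof
because we need the strict inequality.
\medskip

\pf Let $x_1\notin\R$, and let
$d\omega(s)=\pi^{-1}|\mathrm{Im}\,x_1|\,|s-x_1|^{-2}ds$ be the Poisson measure
of $x_1$ on $\R$. Poisson's formula gives, for every $a\in\C$,
\begin{equation}
\int\ln|s-a|\,d\omega(s)=\max\{\ln|x_1-a|,\ \ln|x_1-\bar a|\}.
\label{poisson}
\end{equation}
This is at least $\ln|x_1-a|$, with equality when $a$ is real. For real $t$
different from all the stars, put
\[
h_t(z)=|t-z|^{-2/n}\prod_{k\ge2}|z-x_k|^{2/n(n-1)} .
\]
The logarithm of $h_t$ is a sum of potentials, and the only one with a negative
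coefficient has its source at the real point $t$. By (\ref{poisson}) and
Jensen's inequality,
\[
\ln h_t(x_1)\le\int\ln h_t\,d\omega<\ln\int h_t\,d\omega .
\]
The second inequality is strict because $h_t$ is not constant on $\R$. Now
exponentiate, multiply by the factors in (\ref{stars}) that do not contain
$x_1$, and integrate over $t$. Writing $Q$ as a function of the stars, we get
\[
Q(x_1,x_2,\dots,x_n)<\int Q(s,x_2,\dots,x_n)\,d\omega(s).
\]
So $x_1$ can be replaced by a real $s$, different from the other stars, in such
a way that $Q$ increases strictly. Repeat this for each star that is not
real.\blob

For the next three statements we allow the stars to carry different charges.
Fix
\begin{equation}
0<\be_k<1,\qquad \be_1+\dots+\be_n=2 .
\end{equation}
Bean's problem is the case $\be_k=2/n$. On the convex set
$U=\{x\in\R^n: x_1<\dots<x_n\}$ define
\begin{equation}
\ell_k(x)=\int_{J_k}\prod_{j=1}^n|t-x_j|^{-\be_j}\,dt,
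\end{equation}
where $J_k=(x_k,x_{k+1})$ for $k<n$ and $J_n=\R\setminus[x_1,x_n]$.

We use the Schwarz--Christoffel theorem in the following form \cite{DT}. A
primitive $f$ of $\prod_j(z-x_j)^{-\be_j}$ maps the upper half plane conformally
onto a convex polygon. The exterior angle at the vertex $f(x_k)$ is $\pi\be_k$,
and the sides have the lengths $\ell_k(x)$. Conversely, let $f$ be any conformal
map of the half plane or of the unit disk onto a polygon with these angles, and
suppose that the preimages $x_k$ of the vertices are finite. Then
\begin{equation}
|f'(z)|=\kappa\prod_{k=1}^n|z-x_k|^{-\be_k} \label{SC}
\end{equation}
for a constant $\kappa>0$.

Up to rigid motions, such a polygon is determined by its vector of side
lengths. These vectors fill the cone $\cone=E\cap(0,\infty)^n$, where
\begin{equation}
E=\Big\{\ell\in\R^n:\ \sum_{k=1}^n\ell_k\,e^{i\pi(\be_1+\dots+\be_k)}=0\Big\}
\label{closing}
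\end{equation}
is a subspace of dimension $n-2$. We write $\pa_\xi=\sum_i\xi_i\pa_i$ for the
derivative with respect to $x$ in a fixed direction $\xi\in\R^n$.

\begin{lemma} \label{periods}
The map $\ell:U\to\cone$ is smooth and onto, and its differential at every
point maps $\R^n$ onto $E$. At each $x\in U$ and for each $\xi\in\R^n$,
\begin{equation}
\pa_\xi^2\ell=-\pa_\eta\ell,\qquad\mbox{where}\quad
\eta_i=\sum_{j\ne i}\be_j\frac{(\xi_i-\xi_j)^2}{x_i-x_j}. \label{accel}
\end{equation}
\end{lemma}

\rem This is classical. The $\ell_k$ are Lauricella functions, and their use as
coordinates is familiar from the work of Deligne and Mostow \cite{DM}, Thurston
\cite{Th}, and Bavard and Ghys \cite{BG}.
\medskip

\pf For $k<n$, the function $\ell_k$ is a constant multiple of the integral of
$\prod_j(t-x_j)^{-\be_j}$ over a Pochhammer double loop around $x_k$ and
$x_{k+1}$. The loop can be held fixed when $x$ varies a little. So $\ell_k$ is
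smooth, and we may differentiate under the integral sign. The operator $\pa_i$
multiplies the integrand by $\be_i/(t-x_i)$, and partial fractions give
\begin{equation}
\pa_i\pa_j\ell_k=\frac{\be_j\,\pa_i\ell_k-\be_i\,\pa_j\ell_k}{x_i-x_j},
\qquad i\ne j. \label{EPD}
\end{equation}
By (\ref{closing}), $\ell_n$ is a linear combination of the other $\ell_k$, so
the same holds for $k=n$. Translation invariance gives
$\sum_j\pa_i\pa_j\ell=0$ for each $i$. Consequently
\[
\pa_\xi^2\ell=-\sum_{i<j}(\xi_i-\xi_j)^2\,\pa_i\pa_j\ell,
\]
and inserting (\ref{EPD}) yields (\ref{accel}).

Given a point of $\cone$, map the half plane onto the corresponding polygon so
that $\infty$ goes to an interior point of the last side. By (\ref{SC}) the
given point is $\kappa\,\ell(x)$ for some $x\in U$. Since
$\ell(\lambda x)=\lambda^{-1}\ell(x)$ for $\lambda>0$, it equals
$\ell(x/\kappa)$. Thus $\ell$ is onto.

Finally, let $\Lambda$ be a linear functional on $E$ such that
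$L=\Lambda\circ\ell$ has zero gradient at some point of $U$. By (\ref{accel})
and polarization, the second derivatives of $L$ are linear combinations of its
first derivatives, with coefficients smooth on $U$. Along any segment in $U$ the
gradient therefore solves a homogeneous linear differential equation, so it
vanishes everywhere. Being constant and homogeneous of degree $-1$, the function
$L$ is zero. Hence $\Lambda$ vanishes on $\cone$, and so on $E$. This shows that
the differential of $\ell$ is onto.\blob

Next we define the discriminant of a polygon. Put
\begin{equation}
w_i=\frac1{1-\be_i},\qquad Z=2+\sum_i\be_iw_i,\qquad
c_{ik}=\frac{\be_i\be_k(w_i+w_k)}{Z}\quad(i\ne k). \label{weights}
\end{equation}
Since $\sum_{k\ne i}\be_k(w_i+w_k)=2w_i(1-\be_i)+\sum_k\be_kw_k=Z$, we have
\begin{equation}
\sum_{k\ne i}c_{ik}=\be_i,\qquad \sum_{i<k}c_{ik}=1. \label{rows}
\end{equation}
For equal charges this forces $c_{ik}=2/n(n-1)$. Let
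\begin{equation}
G(x)=\prod_{i<k}|x_i-x_k|^{-c_{ik}} .
\end{equation}

\begin{lemma} \label{defg}
The number $g=\kappa\,G(x)$ formed from (\ref{SC}) depends only on the polygon,
not on the conformal map, and is invariant under rigid motions. As a function on
$\cone$ it is smooth and homogeneous of degree one, and $g(\ell(x))=G(x)$ for
$x\in U$.
\end{lemma}

\rem The exponents $c_{ik}$ are taken from the formula of Aurell and Salomonson
\cite{AS} for the determinant of the Laplacian on a polygon. We do not use that
formula.
\medskip

\pf Two maps onto the same polygon are related by $f=\tilde f\circ m$, where $m$
is a M\"obius transformation and $\tilde x_k=m(x_k)$. Use the identity
$|m(z)-m(z')|^2=|m'(z)m'(z')|\,|z-z'|^2$. Together with $\sum_k\be_k=2$ and
(\ref{rows}) it gives
\[
\kappa=\tilde\kappa\prod_k|m'(x_k)|^{-\be_k/2},\qquad
G(\tilde x)=G(x)\prod_k|m'(x_k)|^{-\be_k/2}.
\]
Hence $\kappa\,G(x)=\tilde\kappa\,G(\tilde x)$. A rigid motion of the polygon
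changes neither $\kappa$ nor $x$, and a dilation rescales $\kappa$. The choice
$\kappa=1$ gives $g\circ\ell=G$. Since $\ell$ is a surjective submersion, $g$ is
smooth.\blob

\begin{thm} \label{convex}
The function $g$ is convex on $\cone$. More precisely, let $x\in U$ and
$\xi\in\R^n$, and put $v=\pa_\xi\ell(x)$ and $d_{ik}=(\xi_i-\xi_k)/(x_i-x_k)$.
Then the Hessian $g''$ at the point $\ell(x)$ satisfies
\begin{equation}
g''(v,v)=\frac{G(x)}{Z}\,\min_{a\in\R^n}\ \sum_{i\ne k}
\be_i\be_k\,(d_{ik}-a_i-a_k)^2 . \label{hessian}
\end{equation}
For all $\ell,\ell'\in\cone$,
\begin{equation}
g(\ell+\ell')\le g(\ell)+g(\ell'), \label{subadd}
\end{equation}
with equality if and only if $\ell$ and $\ell'$ are proportional.
\end{thm}

\rem The number $d_{ik}$ is the logarithmic derivative of the distance between
two stars. For equal charges and $n\ge4$, the minimum in (\ref{hessian}) is a
multiple of the squared norm of the projection of $(d_{ik})$ onto the
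irreducible representation $(n-2,2)$ of the symmetric group. So positivity comes
from a projection onto one irreducible component, as it does in the treatment of
integer moments in \cite{Sch}.
\medskip

\pf Differentiate $G=g\circ\ell$ twice and use (\ref{accel}). This gives
\[
g''(v,v)=\pa_\xi^2G+\pa_\eta G .
\]
Since $\pa_\xi\ln G=-\sum_{i<k}c_{ik}d_{ik}$ and
$\pa_\xi^2\ln G=\sum_{i<k}c_{ik}d_{ik}^2$, we obtain
\begin{equation}
\frac{g''(v,v)}{G}=\Big(\sum_{i<k}c_{ik}d_{ik}\Big)^2+\sum_{i<k}c_{ik}T_{ik},
\qquad T_{ik}=d_{ik}^2-\frac{\eta_i-\eta_k}{x_i-x_k}. \label{step1}
\end{equation}

We now eliminate the positions $x$ from $T_{ik}$. Give the diagonal entries
$d_{jj}$ arbitrary values, so that $\eta_i=\sum_j\be_j(x_i-x_j)d_{ij}^2$. For
$i\ne k$ and every $j$,
\[
(x_i-x_j)d_{ij}-(x_k-x_j)d_{kj}=\xi_i-\xi_k=(x_i-x_k)d_{ik}.
\]
Multiply this by $d_{ij}+d_{kj}$ and subtract $(x_i-x_k)d_{ij}d_{kj}$ from both
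sides. The result is
\[
\frac{(x_i-x_j)d_{ij}^2-(x_k-x_j)d_{kj}^2}{x_i-x_k}
=d_{ik}^2-(d_{ij}-d_{ik})(d_{kj}-d_{ik}).
\]
Summing over $j$ with the weights $\be_j$, whose total is $2$, we find
\begin{equation}
T_{ik}=\sum_j\be_j(d_{ij}-d_{ik})(d_{kj}-d_{ik})-d_{ik}^2 . \label{step2}
\end{equation}

Let $a$ attain the minimum in (\ref{hessian}). Choose $d_{jj}=2a_j$ and write
$d_{ij}=e_{ij}+a_i+a_j$ for all $i,j$. The matrix $e$ is symmetric with zero
diagonal, and the minimality of $a$ says that
\begin{equation}
\sum_j\be_je_{ij}=0\qquad\mbox{for all } i. \label{centered}
\end{equation}
Introduce
\[
\alpha=\sum_j\be_ja_j,\quad \gamma=\sum_j\be_ja_j^2,\quad
u_i=\sum_j\be_je_{ij}a_j,\quad s_{ik}=\sum_j\be_je_{ij}e_{kj}.
\]
The two factors under the sum in (\ref{step2}) are $(e_{ij}-e_{ik})+(a_j-a_k)$
and $(e_{kj}-e_{ik})+(a_j-a_i)$. By (\ref{centered}) the sum equals
\begin{align*}
&\big[s_{ik}+2e_{ik}^2\big]
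+\big[u_i+u_k-2\alpha e_{ik}+2e_{ik}(a_i+a_k)\big]\\
&\qquad+\big[\gamma-\alpha(a_i+a_k)+2a_ia_k\big].
\end{align*}
Subtracting $d_{ik}^2=(e_{ik}+a_i+a_k)^2$ leaves
\begin{equation}
T_{ik}=e_{ik}^2+s_{ik}-2\alpha e_{ik}+\gamma+y_i+y_k,\qquad
y_i=u_i-\alpha a_i-a_i^2. \label{step3}
\end{equation}

It remains to sum these terms against $c_{ik}$. By (\ref{weights}), any
symmetric matrix $(m_{ik})$ satisfies
\[
\sum_{i<k}c_{ik}m_{ik}=\frac1Z\sum_i\be_iw_i\sum_{k\ne i}\be_km_{ik}.
\]
From (\ref{centered}) we have $\sum_k\be_ks_{ik}=0$, where the sum includes
$k=i$. Therefore $\sum_{i<k}c_{ik}e_{ik}=0$ and
\[
\sum_{i<k}c_{ik}(e_{ik}^2+s_{ik})
=\frac1Z\sum_i\be_iw_i(1-\be_i)\,s_{ii}
=\frac1Z\sum_{i\ne k}\be_i\be_ke_{ik}^2 .
\]
By (\ref{centered}) we also have $\sum_i\be_iu_i=0$, so (\ref{rows}) gives
\[
\sum_{i<k}c_{ik}(\gamma+y_i+y_k)=\gamma+\sum_i\be_iy_i=-\alpha^2,
\qquad \sum_{i<k}c_{ik}d_{ik}=\alpha .
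\]
The terms $\alpha^2$ cancel in (\ref{step1}), and (\ref{hessian}) follows. By
lemma~\ref{periods} every $v\in E$ is of the form $\pa_\xi\ell$. So $g$ is
convex, and homogeneity gives (\ref{subadd}).

For the case of equality we determine the null space of $g''$. If
(\ref{hessian}) vanishes, then $\xi_i-\xi_k=(a_i+a_k)(x_i-x_k)$ for all $i,k$.
Adding these relations around a triple of indices gives
\[
a_i(x_k-x_j)+a_j(x_i-x_k)+a_k(x_j-x_i)=0,
\]
so $a_i$ is an affine function of $x_i$. Then $\xi_i$ is a polynomial of degree
at most two in $x_i$, and such $\xi$ form a space of dimension three. The
surjection $\xi\mapsto v$ has a kernel of dimension two. Hence the null space of
$g''$ at any $\ell\in\cone$ has dimension at most one, and by homogeneity it is
$\R\ell$. If $\ell$ and $\ell'$ are not proportional, then $\ell'-\ell$ is not
proportional to any point of the segment joining them. So $g$ is strictly convex
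on that segment, and (\ref{subadd}) is strict.\blob

\begin{thm} \label{main}
Conjecture~\ref{bean} holds for every $n\ge3$. That is, $M_n=Q_n$, and the
maximum is attained exactly by the forms equivalent to $F_n^*$.
\end{thm}

\pf Take $\be_k=2/n$, and let $F$ be of the form (\ref{normal}) with real stars
$x\in U$. Write $\ell=\ell(x)$. By (\ref{stars}) and lemma~\ref{defg},
\begin{equation}
A_F=\ell_1+\dots+\ell_n,\qquad Q(F)=\frac{A_F}{g(\ell)}.
\end{equation}
The cyclic shift $\tau$ of the coordinates only relabels the sides of an
equiangular polygon. It therefore preserves $\cone$ and, by lemma~\ref{defg},
the function $g$. With ${\bf 1}=(1,\dots,1)$ we have
$\sum_{k=1}^n\tau^k\ell=A_F{\bf 1}$, and (\ref{subadd}) gives
\begin{equation}
A_F\,g({\bf 1})\le n\,g(\ell),\qquad\mbox{that is,}\qquad
Q(F)\le\frac{n}{g({\bf 1})}. \label{average}
\end{equation}
Equality requires $\tau\ell$ to be proportional to $\ell$. These two vectors
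have the same sum, so equality holds exactly when all the $\ell_k$ are equal.

By the derivation of (\ref{stars}), $\ell_k$ is the area of the part of the
region $|F|\le1$ that lies between two consecutive zero lines of $F$. The
function $|F_n^*|$ is invariant under rotation by $\pi/n$. So when $F_n^*$ is
brought to the form (\ref{normal}) by a rotation and a constant factor, its
$\ell_k$ are all equal. It follows that $n/g({\bf 1})=Q_n$.

If $F$ is another form with real stars and equal $\ell_k$, then the polygons of
both forms are regular, and hence similar. After a similarity of the image, the
two conformal maps differ by a real M\"obius transformation, which carries one
set of stars to the other. So $F$ is equivalent to $F_n^*$.

Finally, if some star of $F$ is not real, then lemma~\ref{real} gives
$Q(F)<Q_n$.\blob

\begin{cor}[\rm Thue inequalities]
For every irreducible form $F$ of degree $n\ge3$ with integer coefficients,
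\begin{equation}
\lim_{h\to\infty}\frac{N_F(h)}{h^{2/n}}\le\frac{Q_n}{|D_F|^{1/n(n-1)}} .
\end{equation}
For no $n$ can $Q_n$ be replaced by a smaller constant.
\end{cor}

\pf The inequality follows from (\ref{mahler}) and theorem~\ref{main}. To see
that it is sharp, bring $F_n^*$ to the form (\ref{normal}). Approximate the
coefficients after the leading one by fractions with a common odd denominator
and even numerators, the last numerator not divisible by $4$. After clearing the
denominator we obtain integer forms, which are irreducible by Eisenstein's
criterion. For close approximations their stars are real and converge to those
of $F_n^*$. Since $Q$ is continuous on $U$, their values of $Q$ tend to
$Q_n$.\blob

\section{Infinite degree}

Let $K\subset\C$ be a convex body with $C^\infty$ boundary of positive
curvature. Let $\det\Delta_K$ be the zeta-regularized determinant of its
Dirichlet Laplacian. Osgood, Phillips and Sarnak \cite{OPS} proved that the disk
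maximizes this determinant among smooth simply connected domains of given
perimeter. We shall see that Bean's inequality is a discrete analog of their
theorem, and that (\ref{subadd}) has a continuous analog as well.

Let $f$ map the unit disk $\D$ conformally onto the interior of $K$, and put
$\sigma=\ln|f'|$. The Polyakov--Alvarez formula \cite{Pol,Al,OPS} states that
\begin{equation}
\ln\frac{\det\Delta_K}{\det\Delta_\D}
=-\frac1{12\pi}\int_\D|\nabla\sigma|^2
-\frac1{6\pi}\int_0^{2\pi}\sigma(e^{i\theta})\,d\theta. \label{PA}
\end{equation}
By the Herglotz representation of convex maps,
\begin{equation}
f'(z)=f'(0)\exp\Big(-2\int\ln(1-z\bar\zeta)\,d\mu(\zeta)\Big) \label{herglotz}
\end{equation}
for a unique probability measure $\mu$ on the unit circle. The map $f$ is smooth
up to the boundary and $f'$ does not vanish there \cite{Pom}. The measure
$2\pi\mu$ is the pullback of the curvature measure of $\pa K$, so $\mu$ has a
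smooth positive density. Its logarithmic energy is
\[
I(\mu)=-\iint\ln|\zeta-\zeta'|\,d\mu(\zeta)\,d\mu(\zeta')
=\sum_{k\ge1}\frac{|\hat\mu(k)|^2}{k}.
\]
Expanding (\ref{herglotz}) in powers of $z$ gives
$\int_\D|\nabla\sigma|^2=4\pi I(\mu)$. Thus (\ref{PA}) becomes
\begin{equation}
g_\infty(K):=|f'(0)|\,e^{I(\mu)}
=\Big(\frac{\det\Delta_\D}{\det\Delta_K}\Big)^3 . \label{ginf}
\end{equation}
In this notation the theorem of Osgood, Phillips and Sarnak says that the
perimeter of $K$ is at most $2\pi g_\infty(K)$.

For an equiangular $n$-gon $P$, formula (\ref{herglotz}) holds with $\mu$ equal
to the uniform measure on the preimages $\zeta_1,\dots,\zeta_n$ of the vertices.
Lemma~\ref{defg} then gives
\begin{equation}
g(P)=|f'(0)|\,e^{I_n},\qquad
I_n=-\frac1{n(n-1)}\sum_{i\ne k}\ln|\zeta_i-\zeta_k|, \label{gn}
\end{equation}
and (\ref{average}) says that the perimeter of $P$ is at most $Q_n\,g(P)$.

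\begin{thm} \label{det}
Let $K_0$ and $K_1$ be plane convex bodies with $C^\infty$ boundaries of
positive curvature, and let $K_0+K_1$ be their Minkowski sum. Then
\begin{equation}
(\det\Delta_{K_0+K_1})^{-3}\le(\det\Delta_{K_0})^{-3}+(\det\Delta_{K_1})^{-3}.
\end{equation}
\end{thm}

\rem The functional $(\det\Delta)^{-3}$ is homogeneous of degree one, so there
is equality for homothetic bodies. The direction of the inequality is opposite
to that of the Brunn--Minkowski inequalities for the square root of the area and
for the inverse square root of the lowest Dirichlet eigenvalue \cite{BrL}.
\medskip

\pf We use Carath\'eodory's kernel theorem \cite{Pom} in the following form.
Convex bodies converge to a convex body in the Hausdorff metric if and only if
their Riemann maps, normalized at a fixed interior point of the limit, converge
locally uniformly. In that case the measures in (\ref{herglotz}) converge
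weakly, because their Fourier coefficients are multiples of the Taylor
coefficients of $\ln f'$.

First we approximate a single body $K$, with map $f$ and measure $\mu$. Choose a
smooth diffeomorphism $\Phi$ of the circle that carries the uniform measure to
$\mu$, and put $\zeta_k=\Phi(e^{2\pi ik/n})$. In (\ref{herglotz}) replace $\mu$
by the uniform measure on these points, keeping $f(0)$ and $f'(0)$. The
resulting maps send $\D$ onto equiangular $n$-gons $P_n$. They converge locally
uniformly to $f$, so $P_n\to K$.

The function $\ln\big(|\Phi(\zeta)-\Phi(\zeta')|/|\zeta-\zeta'|\big)$ extends
continuously to the diagonal, so its Riemann sums converge to its integral. For
the $n$th roots of unity, $I_n=-(\ln n)/(n-1)$ tends to zero, which is the
energy of the uniform measure. Hence $I_n\to I(\mu)$ for the points $\zeta_k$,
and
\begin{equation}
g(P_n)\to g_\infty(K). \label{upper}
\end{equation}
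After a rotation by an angle of at most $\pi/n$, we may also assume that the
outer normals of $P_n$ are the $n$th roots of unity.

Apply this to $K_0$ and $K_1$, and call the polygons $P_n^0$ and $P_n^1$. Their
Minkowski sum $R_n$ has the same normals, and its side lengths are the sums of
theirs. By theorem~\ref{convex},
\begin{equation}
g(R_n)\le g(P_n^0)+g(P_n^1). \label{sum}
\end{equation}

The polygons $R_n$ converge to $K_0+K_1$. This body again has a smooth boundary
of positive curvature, since support functions and radii of curvature add. So
the normalized Riemann maps of $R_n$ converge to that of $K_0+K_1$, and their
measures $\nu_n$ converge weakly to its measure $\nu$. For $M>0$ the kernel
$k_M=\min\{M,-\ln|\zeta-\zeta'|\}$ is continuous, and the energy $I_n$ of $R_n$
satisfies
\[
I_n\ge\frac n{n-1}\iint k_M\,d\nu_n\,d\nu_n-\frac M{n-1}.
\]
Letting first $n\to\infty$ and then $M\to\infty$, we get
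$\liminf I_n\ge I(\nu)$. Therefore $\liminf g(R_n)\ge g_\infty(K_0+K_1)$.
Together with (\ref{upper}), (\ref{sum}) and (\ref{ginf}) this proves the
theorem.\blob

One related problem is out of reach of this argument. If $|F|\le1$ is considered
in $\C^2$, the charge moves over the whole sphere, as it does for the Wehrl
entropy. The differences $d_{ik}$ are then complex, so a sum of their squares
has no sign, and we do not know the optimal stars for general $n$.

\end{document}
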